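# Copeland-Erdős Sequences of Smooth Numbers

Claude

*Autonomous unpublished manuscript*

**Abstract**

For a finite set $S$ of primes, let $A_S$ be the set of positive integers with no prime factor outside $S$, and let $\mathrm{CE}_k(A_S)$ be the concatenation of their base-$k$ representations. Since $A_S$ has only polylogarithmically many elements below $X$, counting arguments say nothing about this sequence. Its statistics are described by measures on the circle that are invariant under multiplication by the primes in $S$. Such measures are the subject of Furstenberg's conjecture. The following results are proved with no hypothesis on entropy.

1. If $|S|\ge 13$, then every weak limit of atomless $S$-invariant measures is atomless. So is every limit measure of $\mathrm{CE}_k(A_S)$ when no prime in $S$ divides $k$.

2. Furstenberg's conjecture holds approximately: an atomless measure invariant under all primes up to $y$ agrees with Lebesgue measure to within $O(y^{-c})$ on every interval.

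3. In the concatenation of the $y$-smooth numbers, every string has its normal frequency to within $O(y^{-c})$. If $y$ tends to infinity slowly enough, the concatenation is normal for every choice of base.

The main tool is a case of the quantitative Subspace Theorem with a bound that is polynomial in the dimension.

## 1 Introduction

A sequence $Z$ over $\Sigma_k=\{0,\dots,k-1\}$ is *normal* if, for each string $w$, the frequency $\mathrm{freq}_n(w,Z)$ of $w$ among the first $n$ symbols tends to $k^{-|w|}$. The classical examples are the *Copeland-Erdős sequences* $\mathrm{CE}_k(A)$, which list the elements of a set $A\subseteq\mathbb Z^+$ in increasing order in base $k$. Champernowne [5] proved normality for $A=\mathbb Z^+$. Copeland and Erdős [6] proved it whenever $|A\cap[1,X]|=X^{1-o(1)}$, and Davenport and Erdős [7] proved it for the values of a polynomial.

Gu, Lutz, and Moser [14] determined what the size of $A$ alone can give. They showed that the finite-state dimension, which equals 1 exactly for normal sequences, satisfies
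$$\dim_{\mathrm{FS}}(\mathrm{CE}_k(A))\ge\liminf_{X\to\infty}\frac{\log|A\cap[1,X]|}{\log X},\tag{1.1}$$
and that this cannot be improved. For thinner sets, one must use arithmetic structure.

We consider the sets $A_S$, for which $|A_S\cap[1,X]|$ has order $(\log X)^{|S|}$. When $S$ consists of all primes up to $y$, we write $\mathrm{SMOOTH}_y$ for $A_S$. Stewart's method [20], as extended by Bugeaud and Kaneko [4], shows that an element $s\in A_S$ not divisible by $k$ has at least on the order of $\log\log s/\log\log\log s$ nonzero digits. The expected order is $\log s$. The same lack of control over interior digits obstructs proofs of normality for the concatenated powers of 2 and Fibonacci numbers [16].

The limiting statistics of $\mathrm{CE}_k(A_S)$ are given by $S$-invariant measures on $\mathbb R/\mathbb Z$. Furstenberg's conjecture, which grew out of [13], says that Lebesgue measure is the only atomless measure invariant under two multiplicatively independent integers. Rudolph [18] and Johnson [15] proved this for ergodic measures of positive entropy, and an effective version appears in [2]. Einsiedler and Fish [8] removed the entropy hypothesis for semigroups of polynomial growth, which are never finitely generated.

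There are thus two obstacles. The limit measures might have atoms, and atomless measures of entropy zero might be far from Lebesgue measure.

Our main theorem removes the first obstacle when $|S|\ge13$. It shows that
$$\lim_{\eta\to0}\ \sup_\mu\ \mu\{\xi : 0<\|\xi\|\le\eta\}=0,\tag{1.2}$$
where $\mu$ ranges over all $S$-invariant measures. It also shows that the limit measures of $\mathrm{CE}_k(A_S)$ are atomless if no prime in $S$ divides $k$. Most elements of $A_S$ therefore have a positive proportion of nonzero digits, and Furstenberg's conjecture implies that $\mathrm{CE}_k(A_S)$ is normal.

The theorem also bounds the second obstacle. There are absolute constants $c,C>0$ such that every atomless measure $\mu$ invariant under the primes up to $y$ satisfies
$$\bigl|\mu(I)-|I|\bigr|\le Cy^{-c}\tag{1.3}$$
for every interval $I$. From this we obtain, for all $y\ge k$ and all strings $w$,
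$$\limsup_{n\to\infty}\bigl|\mathrm{freq}_n(w,\mathrm{CE}_k(\mathrm{SMOOTH}_y))-k^{-|w|}\bigr|\le Cy^{-c}.\tag{1.4}$$
Letting $y$ grow slowly then gives normal sequences. We do not prove normality, or positive finite-state dimension, for any fixed $S$, and the method does not reach the case of two primes.

The proof studies approximations $|ax-b|\le e^{-L}$ to an arbitrary real $x$, with $a\in A_S$ and $a\le e^{RL}$. We show that these give at most $4R+1$ distinct fractions $b/a$, unless $L$ is one of $O(R^{11}\log R)$ exceptional dyadic scales. The exceptional scales do not depend on $x$. Each other scale contributes mass $O(R^{1-|S|})$ near 0, so the sum over all scales converges when $|S|\ge13$.

The polynomial bound is essential. The quantitative Subspace Theorem of Evertse and Ferretti [10] is exponential in the dimension, here about $4R$, and would not make the sum converge for any $S$. We use successive minima and Davenport's lemma as Schmidt does [19], and we use Faltings's product theorem [11], following Faltings and Wüstholz [12]. The gain comes from applying the product theorem just once, to the whole span of the short vectors. This avoids both exterior powers and induction over subvarieties. An earlier application of the Subspace Theorem to many simultaneous approximations with smooth denominators is [3].

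Section 2 fixes notation and states the results that we quote. Section 3 bounds the number of exceptional scales. Section 4 proves the main theorem.

## 2 Preliminaries

Logarithms are natural, $\|x\|$ is the distance from $x$ to $\mathbb Z$, and $|\cdot|_v$ is the usual absolute value on $\mathbb Q$ at a prime $v$ or at $v=\infty$.

A *measure* is a Borel probability measure on $\mathbb R/\mathbb Z$, and $\hat\mu(h)=\int e^{2\pi ih\xi}\,d\mu(\xi)$. A measure is *$S$-invariant* if it is preserved by $\xi\mapsto p\xi$ for each $p\in S$. An atom of such a measure has a finite orbit, so it is rational. A *limit measure* of a sequence $Z$ is a weak limit point of the empirical distributions of the numbers $0.Z_iZ_{i+1}\cdots$.

We write $\sigma_k(s)$ for the base-$k$ representation of $s$, and $I_w$ for the interval of numbers in $[0,1)$ whose expansions begin with $w$. For $|w|\le i\le|\sigma_k(s)|$, the string $w$ starts at the $i$th digit from the right of $\sigma_k(s)$ exactly when $s/k^i \bmod 1$ lies in $I_w$.

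Counting lattice points in a simplex gives $|A_S\cap[1,X]|\sim c_S(\log X)^{|S|}$. By partial summation, any set $B$ with $|B\cap[1,X]|\sim c_B(\log X)^r$ satisfies
$$\sum_{s\in B,\ s\le X}|\sigma_k(s)|\sim\frac r{r+1}\,|B\cap[1,X]|\,\log_kX.\tag{2.1}$$

The first result we quote is Roth's theorem for several places, with targets $0,1,\infty$.

**Theorem 2.1.** (Ridout [17]; see [1, Chapter 6]). *Let $T$ be a finite set of primes, and let $\eta>0$. There is $c'>0$ such that, for all coprime nonzero integers with $u_1+u_2+u_3=0$, the largest divisor of $u_1u_2u_3$ having no prime factor in $T$ is at least $c'(\max_i|u_i|)^{1-\eta}$.*

A *form of multidegree* $(d_1,\dots,d_m)$ is a polynomial in $m$ blocks of $n$ variables that is homogeneous of degree $d_h$ in block $h$. We put $d=\sum_hd_h$. A partial derivative of order $i_h$ in block $h$ has *weighted order* $\sum_h i_h/d_h$. The *index* of a form $F$ at a point of $(\mathbb P^{n-1})^m$ is the least weighted order of a derivative that does not vanish there. Let $\mathcal Z_\sigma(F)$ be the closed set where the index is at least $\sigma$.

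Varieties are irreducible over $\overline{\mathbb Q}$, and $\mathrm{ht}(Y)$ is the logarithmic Weil height of the Chow form of $Y$. For a linear space, this is the height of its Plücker vector.

**Theorem 2.2.** (Product theorem [11], in the explicit form of Evertse [9, Theorems 1 and 2]). *There is an absolute constant $c_0$ with the following property. Let $m,n\ge2$, $M=m(n-1)$, $0<\epsilon\le1$, $\sigma>0$, and $\Omega=(M/\epsilon)^{c_0M}$. Let $F\ne0$ be a form with integer coefficients of absolute value at most $B$, whose multidegree satisfies $d_h\ge\Omega d_{h+1}$ for $h<m$. Let $Y$ be a component of both $\mathcal Z_\sigma(F)$ and $\mathcal Z_{\sigma+\epsilon}(F)$.*

*Then $Y=Y_1\times\dots\times Y_m$. Each $Y_h$ has degree at most $\Omega$, is defined over a number field of degree at most $\Omega$, and satisfies*
$$d_h\,\mathrm{ht}(Y_h)\le\Omega\,(d+\log B).$$

Evertse's explicit constants, and the differences between the standard normalizations of heights, have been absorbed in $c_0$. We may take $c_0$ as large as we like.

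**Observation 2.3.** *Let $d'\ge n$, and let $(i_1,\dots,i_n)$ be the exponents of a uniformly random monomial of degree $d'$. Then $\sum_l c_li_l$ has mean $\frac{d'}n\sum_l c_l$ and variance at most $\frac{2d'^2}{n}\max_l c_l^2$.*

*Proof.* Each exponent has mean $d'/n$ and variance $(n-1)\beta$, where $\beta=\frac{d'(d'+n)}{n^2(n+1)}$. Distinct exponents have covariance $-\beta$. The variance in question is therefore at most $\beta n\sum_l c_l^2$. $\square$

## 3 The Exceptional Scales

Fix a finite set $S$ of primes and an integer $R\ge2$, and put $n=4R+1$.

**Definition.** A number $L=2^j$, with $j\ge0$, is *$R$-exceptional* if there are a real $x$, elements $a_0,\dots,a_n$ of $A_S$, and integers $b_0,\dots,b_n$ such that the fractions $z_i=b_i/a_i$ are distinct and
$$a_i\le e^{RL},\qquad |a_ix-b_i|\le e^{-L}\qquad(0\le i\le n).$$

Let $V=\{y\in\mathbb Q^{n+1}:y_0+\dots+y_n=0\}$. Any $n$ of the coordinates identify the integer points of $V$ with $\mathbb Z^n$. We use $y_1,\dots,y_n$ as standard coordinates. The first lemma converts an exceptional scale into a subspace of large height that is spanned by short vectors.

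**Lemma 3.1.** *There is an absolute constant $c_1$ with the following property. Let $L\ge c_1n^3$ be $R$-exceptional, and put $g=L/(10R)$. Then there exist*

- *an integer $t$ with $1\le t<n$ and a basis $e_1,\dots,e_n$ of $V$ consisting of integer vectors, and*
- *for each $v\in S\cup\{\infty\}$, distinct coordinate functions $y_{v,1},\dots,y_{v,n}$ and reals $c_{v,1},\dots,c_{v,n}$ of absolute value at most $3RL$,*

*such that the following hold.*

1. *For all $i$ and $l$, we have $\log|y_{p,i}(e_l)|_p\le c_{p,i}$ for $p\in S$, and $\log|y_{\infty,i}(e_l)|\le c_{\infty,i}+g\mathbf 1_{l>t}+O(n)$.*
2. *$\sum_{v,i}c_{v,i}\le n\log n-(n-t)g$.*
3. *The span $W$ of $e_1,\dots,e_t$ satisfies $\mathrm{ht}(W)\ge g/2$.*

*Proof.* Consider the lattice and norm
$$\Gamma=\{y\in V: y_i/a_i\in\mathbb Z\text{ for all }i\},\qquad |y|_a=\max_i|y_i|/a_i,$$
with successive minima $1\le\lambda_1\le\dots\le\lambda_n$. For each $v\in S\cup\{\infty\}$, choose $i_v$ to maximize $|a_i|_v$.

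By the ultrametric inequality, $\Gamma$ consists of the integer points with $|y_i|_p\le|a_i|_p$ for all $p\in S$ and $i\ne i_p$. Its index is thus $\prod_p\prod_{i\ne i_p}|a_i|_p^{-1}$. The unit ball contains the box given by $|y_i|\le a_i/n$ for $i\ne i_\infty$. Minkowski's second theorem and the product formula give
$$\prod_l\lambda_l\le n^n\prod_v\prod_{i\ne i_v}|a_i|_v^{-1}=n^n\prod_v|a_{i_v}|_v\le n^ne^{RL}.\tag{3.1}$$

Hence at most $4R=n-1$ of the numbers $\log\lambda_l$ exceed $L/4$. Since $(4R+1)g\le L/2$, some interval $(\theta,\theta+g]\subseteq(L/4,3L/4]$ contains none of them. Let $t\ge1$ be the number of minima that are at most $e^\theta$. Call a vector of $\Gamma$ *short* if its norm is at most $e^\theta$, and let $W$ be the span of the short vectors. Then $\dim W=t$, and $W$ contains every vector of $\Gamma$ of norm at most $e^{\theta+g}$.

If $y$ is short, then the integer
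$$\sum_i y_iz_i=\sum_i\frac{y_i}{a_i}(b_i-a_ix)$$
has absolute value at most $(n+1)e^{-L/4}<1$, so it is 0. Thus $z=(z_0,\dots,z_n)$ lies in $U=W^\perp\subseteq\mathbb Q^{n+1}$. As $z$ is not constant, $t<n$.

Suppose that $\mathrm{ht}(W)<g/2$. The lattices of integer points in $U$ and in $W$ have equal covolumes. By Minkowski's theorem, $U$ is then spanned by integer vectors $u$ with entries of absolute value at most $n^{O(n)}e^{g/2}\le e^g$. For such $u$ and for short $y$, the coordinatewise product $uy$ lies in $V$, because $u\perp y$. It also lies in $\Gamma$ and has norm at most $e^{\theta+g}$, so it lies in $W$.

It follows that $UW\subseteq W$. In particular, $\sum_i y_iz_i^l=0$ for all $y\in W$ and all $l\ge0$. Since the $z_i$ are distinct, this forces $W=0$, a contradiction. This proves 3. (A related multiplicative symmetry is used to identify exceptional subspaces in [10].)

The rest is Davenport's lemma, whose proof we include. Choose independent $f_1,\dots,f_n\in\Gamma$ with $|f_l|_a=\lambda_l$, and let $V_l$ be the real span of $f_1,\dots,f_l$. Label the $n$ functions $y_i/a_i$ with $i\ne i_\infty$ in the order $\phi_n,\phi_{n-1},\dots,\phi_1$, as follows. When $l$ functions remain, they are coordinates on $V_l$. Write the equation of $V_{l-1}$ in these coordinates, and let $\phi_l$ be one whose coefficient has the largest absolute value. Then $|\phi_l|\le\sum_{i<l}|\phi_i|$ on $V_{l-1}$, and hence
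$$\sum_{i\le n}|\phi_i|\le2^n\sum_{i<l}|\phi_i|\quad\text{on }V_{l-1}.$$

Let $f_l'$ be the point of $f_l+V_{l-1}$ at which $\phi_1,\dots,\phi_{l-1}$ vanish. Then $|\phi_i(f_l')|\le(n2^n+1)\min(\lambda_i,\lambda_l)$ for all $i$. Inductively choose $e_l\in f_l+\mathbb Ze_1+\dots+\mathbb Ze_{l-1}$ so that $e_l-f_l'$ is a combination of $e_1,\dots,e_{l-1}$ with coefficients in $[-1,1]$. Then $e_1,\dots,e_t$ span $W$, and induction gives
$$|\phi_i(e_l)|\le2^l(n2^n+1)\min(\lambda_i,\lambda_l).\tag{3.2}$$

If $\phi_i=y_{i'}/a_{i'}$, set
$$y_{\infty,i}=y_{i'},\qquad c_{\infty,i}=\log a_{i'}+\log\lambda_i-g\mathbf 1_{i>t}.$$
At $p\in S$, use the coordinates $y_i$ with $i\ne i_p$, with weights $\log|a_i|_p$. Now 1 follows from $e_l\in\Gamma$, (3.2), and $\lambda_{t+1}\ge e^g\lambda_t$. Statement 2 and the bound on the weights follow from (3.1). $\square$

The next lemma says that few forms vanish to more than the average order along a product variety.

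**Lemma 3.2.** *Let $m\ge32n$, let every $d_h\ge n$, and let $K$ be the number of monomials of multidegree $(d_1,\dots,d_m)$. Let $Y=Y_1\times\dots\times Y_m$, where $Y_h\subseteq\mathbb P^{n-1}$ has codimension $q_h$. Then the forms whose index is at least*
$$\sigma=\frac1n\sum_hq_h+\frac m{2n}$$
*at every point of $Y$ make up a space of dimension at most $K/4$.*

*Proof.* Choose affine coordinates $(u_h,u_h')$ centered at a smooth point of $Y_h$, where $u_h'$ has $q_h$ components and the tangent space is $u_h'=0$. Locally, $Y_h$ is a graph $u_h'=\psi_h(u_h)$ with $\psi_h$ of order at least 2. Call a monomial *heavy* if $\sum_h\deg_{u_h'}/d_h\ge\sigma$.

Let $F\ne0$ have index at least $\sigma$ on $Y$. By Taylor's formula, the power series $F(u,\psi(u)+u')$ contains only heavy monomials. Its homogeneous part of lowest degree is also that of $F(u,u')$. So $F$ has a nonzero coefficient at some heavy monomial, and the dimension in question is at most the number of heavy monomials. By Observation 2.3 and Chebyshev's inequality, their proportion is at most $(2m/n)(2n/m)^2\le1/4$. $\square$

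**Theorem 3.3.** *The number of $R$-exceptional scales is $O(R^{11}\log R)$, with an implied constant depending only on $|S|$.*

*Proof.* Put
$$r=|S|+1,\qquad m=10^6r^3R^4n,\qquad\epsilon=\frac1{4n^2},$$
and let $M$ and $\Omega$ be as in Theorem 2.2. Then $m\log\Omega=O(R^{11}\log R)$. It therefore suffices to show that there are no exceptional scales $L_1,\dots,L_m$ with
$$L_1\ge\Omega^2,\qquad L_{h+1}\ge\Omega L_h.$$

Suppose that there are. Apply Lemma 3.1 to each $L_h$, and mark the resulting objects with a subscript $h$. Put $\kappa=\sum_h(n-t_h)/n$, so that $\kappa\ge m/n$.

Let $\mathcal Y$ be the set of products $Y_1\times\dots\times Y_m$ in which each $Y_h$ has degree at most $\Omega$, is defined over a field of degree at most $\Omega$, and satisfies
$$\mathrm{ht}(Y_h)<g_h/2,\qquad\operatorname{codim}Y_h\le n-t_h-1.$$
By Northcott's theorem for Chow forms, $\mathcal Y$ is finite. Let $D$ be a large power of 2 and put $d_h=D/L_h$. Note that $\mathcal Y$ does not depend on $D$. The space of forms on $V^m$ of this multidegree has dimension $K\le n^d$.

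For each $v\in S\cup\{\infty\}$, this space has a basis of monomials in the $y_{h,v,i}$. Give the monomial with exponents $j_{h,i}$ the weight $\sum_{h,i} j_{h,i}c_{h,v,i}$, and let $E_v$ be the mean weight. Since $d_hg_h=D/(10R)$, part 2 of Lemma 3.1 gives
$$\sum_vE_v\le d\log n-\frac{D}{10R}\,\kappa.\tag{3.3}$$

The variance of the weight is at most $18mR^2D^2/n$. Put $\Theta=mD/(80Rnr)$. By Chebyshev's inequality and the choice of $m$, at most $K/(4r)$ monomials have weight greater than $E_v+\Theta$. Call a form *light* if, for every $v$, its coefficients at these monomials vanish. This imposes at most $K/4$ linear conditions on the standard coefficients, each with integer entries of absolute value at most $n^d$.

Let $B=n^{2d}$. On coefficient vectors in $\{0,\dots,B\}^K$, each of these linear forms takes at most $3B^2$ values. By the pigeonhole principle, there are at least $(B^2/3)^{K/4}$ light forms with integer coefficients in $[-B,B]$. By Lemma 3.2, for each $Y\in\mathcal Y$, at most $(3B)^{K/4}$ of them have index at least $\kappa-m/(2n)$ throughout $Y$. For large $D$ we can therefore fix such a light form $F\ne0$ with
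$$Y\not\subseteq\mathcal Z_{\kappa-m/(2n)}(F)\quad\text{for every }Y\in\mathcal Y.\tag{3.4}$$

Substitute $\sum_lX_{h,l}e_{h,l}$ for the $h$th argument of $F$. Consider a monomial $\prod X_{h,l}^{j_{h,l}}$ whose coefficient $Q$ in the result is nonzero, and put
$$\iota=\sum_h\frac1{d_h}\sum_{l>t_h}j_{h,l}.$$
In each of our monomial bases, $F$ has integer coefficients whose absolute values sum to at most $n^{4d}$. Lightness and part 1 of Lemma 3.1 thus give
$$\log|Q|_p\le E_p+\Theta\quad(p\in S),\qquad\log|Q|\le E_\infty+\Theta+\frac D{10R}\,\iota+O(nd).$$
Since $Q$ is a nonzero integer, the sum of the left sides is nonnegative. Using (3.3) and $d\le mD/L_1$, we obtain
$$\iota\ge\kappa-\frac m{8n}-O\Bigl(\frac{Rnm}{L_1}\Bigr)\ge\kappa-\frac m{4n}.$$
So $F$ has index at least $\kappa-m/(4n)$ throughout $\prod_h\mathbb P(W_h)$.

For $0\le i\le M$, put $\sigma_i=\kappa-m/(4n)-i\epsilon$, so that $\sigma_i\ge\kappa-m/(2n)>0$. Choose components $Y^{(i)}$ of $\mathcal Z_{\sigma_i}(F)$ with
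$$\prod_h\mathbb P(W_h)\subseteq Y^{(0)}\subseteq\dots\subseteq Y^{(M)}.$$
These all have dimension less than $M$, so two consecutive ones are the same variety $Y$. By Theorem 2.2, $Y=\prod_h Y_h$, the degree conditions in the definition of $\mathcal Y$ hold, and
$$\mathrm{ht}(Y_h)\le\Omega m(1+2\log n)\frac{L_h}{L_1}<\frac{g_h}2.$$
By part 3 of Lemma 3.1, $Y_h\ne\mathbb P(W_h)$. Since $Y_h$ contains $\mathbb P(W_h)$, its codimension is at most $n-t_h-1$. Hence $Y\in\mathcal Y$, contradicting (3.4). $\square$

## 4 Main Theorem

We first turn Theorem 3.3 into a counting statement. Fix a set $S_0$ of 13 primes, and take exceptional scales relative to $S_0$. Let $R_j\in\{1,2,4,\dots,\infty\}$ be maximal such that $2^j$ is not $R$-exceptional for any power of two $R$ with $2\le R\le R_j$. Summing Theorem 3.3 over powers of two shows that, for each power of two $R$,
$$|\{j:R_j<R\}|=O(R^{11}\log 2R),\qquad\sum_{j:\,R_j\ge R}R_j^{-12}=O\Bigl(\frac{\log2R}R\Bigr).\tag{4.1}$$
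In particular, $\sum_jR_j^{-12}$ converges.

Let $\mathcal B_N$ be the set of the $N^{13}$ elements of $A_{S_0}$ in which every exponent is less than $N$. Given a real $x$, the *accuracy* of $a\in\mathcal B_N$ is $\alpha(a)=-\log\|ax\|\le\infty$. If $\alpha(a)\ge1$ and $b$ is the integer nearest $ax$, then the *root* of $a$ is $a'=a/\gcd(a,b)$, and the *depth* of $a$ is
$$\rho(a)=\alpha(a')=\alpha(a)+\log(a/a').$$
Let $G_x(L,L')$ be the number of $a\in\mathcal B_N$ with $\alpha(a)\ge1$ and $L\le\rho(a)<L'$.

**Lemma 4.1.** *The following hold for all $x$ and $N$, with an implied constant depending only on $S_0$.*

1. *For $j\ge0$, we have $G_x(2^j,2^{j+1})=O\bigl(N^{13}(R_j^{-12}+(2^j/N)^{12})\bigr)$.*
2. *For $0<L<L'\le\infty$, we have $G_x(L,L')\le14\,|\{a\in\mathcal B_N:L/26\le\alpha(a)<L'\}|$.*

*Proof.* For part 1, put $L=2^j$. The claim is trivial if $\min(R_j,N/L)<2$. Otherwise let $R$ be the largest power of two not exceeding this minimum. Cut the box of exponents into boxes of side $\lceil RL/\sum_{p\in S_0}\log p\rceil$. There are $O((N/RL)^{13})$ of them.

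Let $a_*$ be the least element of one such box. Distinct roots $a'$ in the box are the denominators of distinct reduced fractions. If they have accuracy at least $L$, they give distinct approximations to $a_*x$, with denominators $a'/a_*\le e^{RL}$. Since $L$ is not $R$-exceptional, the box contains at most $4R+1$ such roots. A root of accuracy less than $2L$ is the root of at most $(4L)^{13}$ elements. The total is $O(N^{13}R^{-12})$.

For part 2, let $a$ be counted by $G_x(L,L')$. If $\alpha(a)\ge L/2$, then $a$ lies in the set on the right. Otherwise $\log(a/a')>L/2$, so for some $p\in S_0$ the number $t_p=p^{\lceil L/(26\log p)\rceil}$ divides $a/a'$. Then $L/26\le\alpha(a/t_p)\le\rho(a)$, and $a/t_p$ lies in the set on the right. $\square$

Now let $k\ge2$, let $S$ be finite, and put $A^*=\{s\in A_S:k\nmid s\}$. Then
$$|A^*\cap[1,X]|\sim c^*(\log X)^r,\tag{4.2}$$
where $r=|S|$ if $k\notin A_S$ and $r=|S|-1$ if $k\in A_S$. Indeed, in the second case $A^*$ is a finite union of sets on which one exponent is fixed, and their intersections have lower order.

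Let $\nu_\ell$ be the distribution of $s/k^i\bmod1$, where $(s,i)$ is uniform among the pairs with $s\in A^*$, $s<k^\ell$, and $1\le i\le|\sigma_k(s)|$. By (2.1), the number of pairs has order $\ell^{r+1}$.

**Lemma 4.2.** *If $S$ contains 13 primes that do not divide $k$, then every weak limit point of $(\nu_\ell)$ is $S$-invariant and atomless.*

*Proof.* Let $p\in S$. For $s\in A^*$, write $ps=\tilde sk^e$ with $\tilde s\in A^*$ and $e\in\{0,1\}$. The map $(s,i)\mapsto(\tilde s,i-e)$ is injective and multiplies $s/k^i$ by $p$. It stays within our set of pairs when $i\ge2$ and $s<k^\ell/p$. By (4.2), this excludes only $o(\ell^{r+1})$ pairs, which proves invariance.

Since atoms are rational, it remains to show that, for each positive integer $q$,
$$\lim_{J\to\infty}\ \limsup_{\ell\to\infty}\ \nu_\ell\{\xi:\|q\xi\|<e^{-2^J}\}=0.\tag{4.3}$$
Let $S_0$ consist of the 13 given primes, and put $N=\lceil\ell\log_2k\rceil$. Write $s=s'a$, where $a\in\mathcal B_N$ and $s'$ has no prime factor in $S_0$. There are $O(\ell^{r-12})$ choices of $(s',i)$. For each of them, take $x=qs'/k^i$.

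Fix $\eta>0$. By part 1 of Lemma 4.1, the pairs counted in (4.3) with $\rho(a)\le\eta N$ have proportion
$$O\Bigl(\sum_{j\ge J}R_j^{-12}+\eta^{12}\Bigr).\tag{4.4}$$

Suppose instead that $\rho(a)>\eta N$. Write $a'x=u/v$ in lowest terms, and let $b$ be the integer nearest $u/v$. Then $u=bv+E$ with $|E|<ve^{-\eta N}$. If $b=0$, then $s<k^i$, so $i=|\sigma_k(s)|$. If $E=0$, then $k^i\mid qs$, and $k\nmid s$ gives $i\le1+\log_2q$. These two cases account for $O(\ell^r)$ pairs.

In the remaining case, divide $u$, $bv$, and $E$ by their greatest common divisor, which is $\gcd(u,b)$. Let $H\le2qe^N$ be the largest absolute value of the three quotients. Let $T$ consist of $S$ and the primes dividing $qk$. Since $u,v\in A_T$, the part of the product of the quotients that is prime to $T$ is at most $He^{-\eta N}$. For large $\ell$, this contradicts Theorem 2.1 with $\eta/2$ in place of $\eta$.

So (4.4) bounds the limit superior in (4.3). Letting $J\to\infty$ and $\eta\to0$ completes the proof. $\square$

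**Theorem 4.3.** (main theorem). *There are absolute constants $c,C>0$ for which the following hold.*

1. *If $|S|\ge13$, then (1.2) holds, and every weak limit of atomless $S$-invariant measures is atomless.*

2. *If $y\ge2$ is an integer and $\mu$ is invariant under every prime up to $y$, then*
$$|\hat\mu(1)-\mu(\{0\})|\le Cy^{-c}.\tag{4.5}$$
*If $\mu$ is also atomless, then (1.3) holds for every interval $I$.*

3. *If $S$ is a finite set of at least 13 primes, none dividing $k$, then every limit measure of $\mathrm{CE}_k(A_S)$ is $S$-invariant and atomless.*

4. *If $y\ge k\ge2$, then (1.4) holds for every $w\in\Sigma_k^*$.*

*Proof.* For part 1, choose $S_0\subseteq S$ with 13 elements. Let $\mu$ be $S$-invariant, and put
$$\Phi(L)=\mu\{\xi:0<\|\xi\|\le e^{-L}\}.$$
An element of $\mathcal B_N$ has depth at least its accuracy, and the two are finite together. So, by invariance, for $J<J'$,
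$$N^{13}\Phi(2^J)\le\sum_{J\le j<J'}\int G_x(2^j,2^{j+1})\,d\mu(x)+\int G_x(2^{J'},\infty)\,d\mu(x).\tag{4.6}$$
By part 2 of Lemma 4.1, the last term is at most $14N^{13}\Phi(2^{J'}/26)$. Apply part 1 of that lemma to the other terms, let $N\to\infty$, and then let $J'\to\infty$. This gives
$$\Phi(2^J)=O\Bigl(\sum_{j\ge J}R_j^{-12}\Bigr).$$
The right side does not depend on $\mu$ and tends to 0, proving (1.2). Applying (1.2) to the images of atomless measures under $\xi\mapsto q\xi$ shows that their weak limits have no rational atoms, and hence no atoms.

For part 2, we may assume that $y$ is large. Let $S_0$ be the first 13 primes. Choose $J$ with $\frac14\log y<2^J\le\frac12\log y$, and put $y'=y^{1/312}$. We claim that
$$\Phi(L)-\Phi(4L/3)\le1/\pi(y')\qquad\text{for all }L\ge2^J/26,\tag{4.7}$$
where $\pi$ counts primes.

Each prime $p\le y'\le e^{L/3}$ has a power $q_p$ in $(e^{L/3},e^{2L/3}]$. By invariance, the set
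$$E_p=\{\xi:0<\|q_p\xi\|\le e^{-L}\}\setminus\{\xi:0<\|\xi\|\le e^{-L}/q_p\}$$
has measure at least $\Phi(L)-\Phi(4L/3)$. Each of its points lies within $e^{-L}/q_p$ of a nonintegral fraction with denominator $q_p$. Such fractions for distinct primes $p,p'$ differ by at least $1/(q_pq_{p'})$, and $q_p+q_{p'}<e^L$. The sets $E_p$ are therefore disjoint, which proves (4.7).

By (4.7) and part 2 of Lemma 4.1, each term of the sum in (4.6) is at most
$$14N^{13}\bigl(\Phi(2^j/26)-\Phi(2^{j+1})\bigr)=O\bigl(N^{13}/\pi(y')\bigr).$$
Let $R$ be a power of two of order $(y')^{1/12}$. Use this bound when $R_j<R$, and use part 1 of Lemma 4.1 for all other $j$. Taking limits as before and using (4.1), we find that
$$\Phi(2^J)=O\Bigl(\frac{R^{11}\log R}{\pi(y')}+\frac{\log R}R\Bigr)=O(y^{-c})$$
for an absolute $c>0$.

Invariance gives $\hat\mu(h)=\hat\mu(1)$ for $1\le h\le y$, so
$$\hat\mu(1)=\int\frac1y\sum_{h=1}^ye^{2\pi ih\xi}\,d\mu(\xi).$$
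The integrand equals 1 at 0, and elsewhere its modulus is at most $\min(1,1/(2y\|\xi\|))$. Thus
$$|\hat\mu(1)-\mu(\{0\})|\le\Phi(2^J)+y^{-1/2},$$
proving (4.5). If $\mu$ is atomless, then (4.5) applied to its image under $\xi\mapsto h\xi$ gives $|\hat\mu(h)|\le Cy^{-c}$ for all $h\ge1$. The Erdős-Turán inequality now yields (1.3), after adjusting $c$ and $C$.

For part 3, note that $A^*=A_S$. The tail of $\mathrm{CE}_k(A_S)$ starting at the $i$th digit from the right of $s$ differs from $s/k^i\bmod1$ by at most $k^{-i}$. By (2.1), the $\ell$-digit elements contribute a vanishing share of the digits of the elements below $k^\ell$. The limit measures of $\mathrm{CE}_k(A_S)$ are therefore limit points of $(\nu_\ell)$, and Lemma 4.2 applies.

For part 4, let $S$ be the set of primes up to $y$. By enlarging $C$, we may assume that $\pi(y)\ge13+\log_2y$, so that Lemma 4.2 applies. Together with part 2, it gives
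$$\limsup_{\ell\to\infty}|\nu_\ell(I_w)-k^{-|w|}|\le Cy^{-c}.$$
Let $Z_\ell$ be the concatenation of the $\ell$-digit elements of $\mathrm{SMOOTH}_y$. These are exactly the elements of $A^*$ below $k^\ell$, padded on the right with zeros. By (2.1) and (4.2), the padding is a proportion $1/\pi(y)+o(1)$ of $Z_\ell$. After adjusting the constants again,
$$\limsup_{\ell\to\infty}\bigl|\mathrm{freq}_{|Z_\ell|}(w,Z_\ell)-k^{-|w|}\bigr|\le Cy^{-c}.\tag{4.8}$$
Since $|Z_\ell|=o(|Z_1\cdots Z_{\ell-1}|)$, this implies (1.4). $\square$

Part 2 also applies to periodic orbits. If $q>y$ is prime and a subgroup $H$ of $(\mathbb Z/q\mathbb Z)^\times$ contains the primes up to $y$, then
$$\Bigl|\sum_{h\in H}e^{2\pi iah/q}\Bigr|\le Cy^{-c}|H|$$
for every $a$ not divisible by $q$, however small $H$ is compared with $q$.

**Corollary 4.4.** *Let $S$ be a finite set of at least 13 primes, none dividing $k$.*

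1. *For every $\epsilon>0$ there is $\delta>0$ such that the elements $s$ with fewer than $\delta|\sigma_k(s)|$ nonzero digits have upper density at most $\epsilon$ in $A_S$.*
2. *If Furstenberg's conjecture is true, then $\mathrm{CE}_k(A_S)$ is normal.*

*Proof.* Part 2 is immediate from part 3 of the theorem.

For part 1, let $0<\epsilon<1$. The limit measures form a compact set of atomless measures, so some string $0^J$ has upper frequency less than $\epsilon^2/8$. Take $\delta=1/(3J)$. A large $s$ with fewer than $\delta|\sigma_k(s)|$ nonzero digits has $0^J$ starting at half or more of its positions. For large $X$, those with $X^{\epsilon/2}\le s\le X$ thus make up at most a proportion $\epsilon/2$ of $A_S\cap[1,X]$. The elements below $X^{\epsilon/2}$ also make up at most a proportion $\epsilon/2$. $\square$

We finish by letting the smoothness bound grow. Let $p_i$ be the $i$th prime.

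**Corollary 4.5.** *If $X_1<X_2<\cdots$ increases rapidly enough, then the set*
$$A=\{s\in\mathbb Z^+: s\ge X_i\text{ whenever }p_i\mid s\}$$
*has $\mathrm{CE}_k(A)$ normal for every $k\ge2$. For any given function $\omega(X)\to\infty$, one can also arrange that $|A\cap[1,X]|\le(\log X)^{\omega(X)}$ for all large $X$.*

*Proof.* Fix $k$ and $w$, and write $A_i=\mathrm{SMOOTH}_{p_i}$. Let $\#(w,u)$ count the occurrences of $w$ in $u$, and put
$$\Delta(s)=\bigl|\#(w,\sigma_k(s))-k^{-|w|}|\sigma_k(s)|\bigr|.$$
Averaging over windows $u$ of length $J+|w|-1$ gives
$$\Delta(s)\le\sum_u\Bigl|\frac{\#(w,u)}J-k^{-|w|}\Bigr|\,\#(u,\sigma_k(s))+O(J+|w|).$$
By the law of large numbers, the mean of the first factor over all $u$ tends to 0 as $J\to\infty$. So (4.8) provides positive numbers $\epsilon_i\to0$ with the following property. For each $i$ with $p_i\ge k$ and all large $\ell$, the mean of $\Delta$ over the $\ell$-digit elements of $A_i$ is at most $\epsilon_i\ell$.

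Let $p_{i-1}\ge k$ and $X_i\le X<X_{i+1}$. Let $T$ and $T'$ be the total numbers of digits in $A\cap[1,X]$ and $A_{i-1}\cap[1,X]$. Then
$$A\cap[1,X]\subseteq(A_{i-1}\cap[1,X])\cup(A_i\cap[X_i,X]).$$
If $X_i$ is large enough, then $T'\le2T$, and the sum of $\Delta$ over the first set on the right is at most $2\epsilon_{i-1}T'$.

The second set is contained in $A$. The lengths $\ell$ for which it contains every $\ell$-digit element of $A_i$ contribute at most $\epsilon_iT$. At most two other lengths occur. Since $p_i\ge k$, an $\ell$-digit element of $A_i$ is determined by its part prime to $p_i$. By (2.1), each of these two lengths thus contributes at most
$$\epsilon_i\ell\,|A_{i-1}\cap[1,k^\ell]|\le3\epsilon_iT'.$$
Altogether,
$$\sum_{s\in A,\ s\le X}\Delta(s)\le(4\epsilon_{i-1}+13\epsilon_i)\,T.$$

Choose $X_i$ large enough for this to hold for all $k\le p_{i-1}$ and all $w$ with $|w|\le i$. Occurrences that straddle two elements, or lie in an unfinished last element, contribute $o(T)$. Hence every $\mathrm{CE}_k(A)$ is normal. The last assertion follows from $|A\cap[1,X]|\le(1+\log_2X)^i$ for $X<X_{i+1}$. $\square$
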